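\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf
Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of
#1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\eps}{\epsilon}
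\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\title{Decay of Correlations for Cylindric Billiard Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove polynomial decay of correlations for a class of semidispersing
billiard flows with arbitrarily many degrees of freedom. The scatterers are
pairwise disjoint cylinders in a flat torus, subject to a geometric condition
that excludes trapping slabs. We show that the collision map is modelled by a
Young tower with exponential tails. Nothing is assumed about the horizon or
about the complexity of the singularities. If $\beta$ is the least codimension
of a horizon, then correlations for the flow decay at the rate
$O(1/t^{\beta-\eps})$ for every $\eps>0$. For $\beta\ge2$ the rescaled position
converges to a nondegenerate Brownian motion.

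Applications include the Lorentz gas in a periodic array of rods, and a
particle that exchanges energy with any number of sliding beads.
\end{abstract}

\section{Introduction}

Melbourne~\cite{M09} introduced a method for proving polynomial decay of
correlations for flows whose Poincar\'e map is modelled by a Young
tower~\cite{Young98}. A principal motivation was the infinite horizon Lorentz
gas, where the collision map mixes quickly and the flow is slowed down by long
free flights. The method was completed in~\cite{M18,BBM}, and it gives the rate
$1/t$ in the planar case.

Mechanical systems with several interacting bodies are billiards in higher
dimensions, and there the missing ingredient is the tower. For strictly convex
scatterers, B\'alint \& T\'oth~\cite{BT08} constructed a tower assuming finite
horizon and subexponential complexity of the singularities. Recently
Canestrari, Chen \& Liverani~\cite{CCL} proved exponential mixing of the
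collision map, and the central limit theorem, without the complexity assumption,
for balls in dimension three with finite horizon.

When only some of the bodies take part in each collision, the scatterers are
not strictly convex: they are cylinders. A collision then has no dispersing
effect along the generators of the cylinder, and hyperbolicity is not uniform.
The qualitative theory of cylindric billiards is well
developed~\cite{KSS89,Szasz94,BCST02}, and Sim\'anyi~\cite{Simanyi04}
characterised ergodicity when the cylinders are disjoint. To our knowledge, no
rate of mixing and no central limit theorem has been published for an ergodic
billiard of this kind. See~\cite{DL} for a recent account of the open problems
concerning several particles.

In this paper we obtain such results for disjoint cylinders in any dimension
$d$, under one further geometric hypothesis (condition~(3) in
Section~\ref{sec-tables}). The main result is that the collision map has a Young
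tower with exponential tails. A {\em horizon} is an affine subspace of positive
dimension that misses the interior of every scatterer. Let $\beta\ge1$ be the
least codimension of a horizon. We deduce that the billiard flow $\phi_t$, with
Liouville measure $\mu$, satisfies
\begin{align} \label{eq-main}
\textstyle \rho_{f,g}(t)=\int f\;g\circ\phi_t\,d\mu-\int f\,d\mu\int g\,d\mu
=O(1/t^{\beta-\eps})
\end{align}
for every $\eps>0$ and all sufficiently regular $f,g$. If $\beta\ge2$, we also
obtain the weak invariance principle for all H\"older observables, including
the velocity.

\begin{rmk}
(i) The probability of no collision up to time $t$ is $O(1/t^\beta)$, see
Proposition~\ref{prop-tail}. This probability is expected to govern the decay of
correlations~\cite{Dettmann,NSV}. We do not remove $\eps$
from~\eqref{eq-main}, and we do not prove lower bounds.
\\[.75ex]
(ii) As in~\cite{M09,BBM}, estimate~\eqref{eq-main} requires smoothness in the
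flow direction. The invariance principle does not.
\\[.75ex]
(iii) For three or more freely moving hard balls the cylinders intersect. That
system is not covered by our results.
\end{rmk}

\begin{example}[Lorentz gas of rods]
Consider a periodic array of disjoint infinite round rods in $\R^3$. Suppose
that every plane perpendicular to a rod cuts the interior of a rod with a
different direction. This is automatic if there are at least two directions and
no two are perpendicular. Then~\eqref{eq-main} holds with $\beta\ge1$. If the
directions span $\R^3$, then no plane is a horizon. In this case
$\rho_{f,g}(t)=O(1/t^{2-\eps})$ and the particle diffuses normally, however thin
the rods are.
\end{example}

\begin{example}[A particle and $N$ beads]
A point particle of unit mass moves in a flat $3$-torus among disjoint fixed
balls whose interiors meet every plane. In addition, $N$ beads slide without
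friction on closed straight wires. Bead $i$ has mass $M_i$. It is a spheroid,
shorter than its wire, with equatorial radius $r_i$ and with semi-axis
$r_i(1+1/M_i)^{1/2}$ along the wire. (This shape makes the corresponding cylinder
round in the kinetic energy metric.) The tubes swept out by the beads are
embedded, and are disjoint from each other and from the balls. For instance, one
can place balls of radius $0.4$ on the body centred cubic lattice of side $1$, and
run any number of thin tubes through a channel. Collisions are elastic, so the
particle exchanges energy with the beads.

This is a cylindric billiard with $d=N+3$. The base of the $i$'th cylinder
consists of the vectors $(u,-M_i^{-1/2}\la u,e_i\ra e_i')$, $u\in\R^3$, where
$e_i$ is the direction of the wire and $e_i'$ is a standard basis vector in $\R^N$.
Hence Remark~\ref{rmk-three} applies. A horizon projects to a line or a point in
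$\R^3$, so $\beta\ge2$. For every $N$, correlations decay at the rate
$O(1/t^{2-\eps})$, and the particle and the beads converge jointly to Brownian
motion.
\end{example}

\begin{example}[Spherical scatterers]
For disjoint balls, condition~(3) is vacuous. So the results apply to the
periodic Lorentz gas in every dimension, with any horizon.
\end{example}

The paper is arranged as follows. Section~\ref{sec-main} contains the precise
statements and an outline of the proof. Section~\ref{sec-geom} collects geometric
estimates. In Section~\ref{sec-LD} we prove a general large deviation bound,
which is applied in Section~\ref{sec-good} to show that most orbit segments are
hyperbolic and avoid the singularities. The tower is built in
Section~\ref{sec-tower}, and the flow is studied in Section~\ref{sec-flow}.

\section{Statement of the main results}
\label{sec-main}

\subsection{Cylindric billiards}
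\label{sec-tables}

Let $\Gamma$ be a lattice in $\R^d$. A {\em cylinder} is a set
\[
\sigma=\{q\in\R^d:|\pi_\sigma q-p_\sigma|\le r_\sigma\}.
\]
Here $\pi_\sigma$ is the orthogonal projection onto a subspace $L_\sigma$, called
the {\em base}, $p_\sigma\in L_\sigma$ and $r_\sigma>0$. We require that
$\dim L_\sigma\ge2$ and that $L_\sigma^\perp$ is spanned by vectors in $\Gamma$.
The {\em depth} of $q$ in $\sigma$ is $r_\sigma-|\pi_\sigma q-p_\sigma|$.

Fix a $\Gamma$-invariant family of cylinders that is finite modulo $\Gamma$. A
{\em span} is a sum of one or more of their bases. We assume:
\begin{itemize}
\item[(1)] The cylinders are pairwise disjoint.
\item[(2)] $\R^d$ is a span.
\item[(3)] If $L\subsetneq L'$ are spans, then every translate of $L$ meets the
interior of a cylinder $\sigma$ with $L_\sigma\subset L'$ and
$L_\sigma\not\subset L$.
\end{itemize}
The {\em table} $Q$ is the complement in $\R^d/\Gamma$ of the interiors of the
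cylinders. The billiard flow $\phi_t$ on $Q\times S^{d-1}$ preserves the
normalised volume $\mu$. The collision map $T:M\to M$ acts on outgoing unit
vectors $(q,v)$ with $q\in\partial Q$. It preserves the probability measure
$d\nu={\rm const}\,\la v,\bn\ra\,dq\,dv$, where $\bn$ is the unit normal pointing
out of the cylinder. We lift orbits to $\R^d$ and write $T^j(q,v)=(q_j,v_j)$.

We use the theorem of Sim\'anyi~\cite{Simanyi04} that {\em conditions (1) and (2)
imply ergodicity of $\phi_t$}, and hence of $T$.

\begin{rmk} \label{rmk-three}
Condition~(3) holds if $L_\sigma\cap L_{\sigma'}^\perp=\{0\}$ for all
$\sigma,\sigma'$, since then $\pi_\sigma L=L_\sigma$ for every span $L$. It fails
for two perpendicular rods in a $3$-torus. There the particle can stay in a slab
that meets only one of the rods, and the probability of staying for $n$
collisions is only polynomially small.
\end{rmk}

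If $L$ is a span, then the cylinders with $L_\sigma\subset L$ define a table $Q_L$
in $L/\pi_L\Gamma$, which again satisfies (1)--(3). We denote its collision measure
by $\nu_L$.

\subsection{The collision map}

Fix a closed fundamental parallelepiped $\cF$ for $\Gamma$. Its lattice
translates are called {\em cells}, and their faces are called {\em walls}. For a
sequence $(a_i)_{i\in\Z}$, the {\em past} is $(a_i)_{i<0}$ and the {\em future} is
$(a_i)_{i\ge0}$.

\begin{thm} \label{thm-tower}
Assume (1)--(3). There is a set $Y\subset M$ with $\nu(Y)>0$ that is measurably
identified with $\cA^\Z$, for a countable alphabet $\cA$, so that the first return
map $F=T^R:Y\to Y$ is the shift. Lift $Y$ so that $q_0\in\cF$. There are constants
$C\ge1$, $\gamma\in(0,1)$ such that:
\begin{itemize}
\item[(T1)] $R$ depends only on $a_0$, and $\nu(y\in Y:R(y)>n)\le C\gamma^n$.
The cylinders and cells containing $q_0,\dots,q_R$ also depend only on $a_0$. In
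particular $q_R\in\cF+\bk(a_0)$ where $\bk:\cA\to\Gamma$.
\item[(T2)] Each letter has positive measure. If $P_1,P_2$ are measurable sets of
pasts, and $H_1,H_2$ are measurable sets of futures all beginning with the same
$s\ge0$ letters, then
\[
\nu(P_1\times H_1)\,\nu(P_2\times H_2)\le
e^{C\gamma^s}\,\nu(P_1\times H_2)\,\nu(P_2\times H_1).
\]
\item[(T3)] If $y,y'\in Y$ have the same letters $a_i$ for $|i|\le s$, then
$\sum_{j=0}^{R}|q_j-q_j'|\le C\gamma^s$.
\end{itemize}
\end{thm}

By (T2) with $s=0$, the measure $\nu|Y$ is within a constant factor of the
product of its past and future marginals. By (T2) for general $s$, the
conditional probability of $a_{-1}$ given the future has a uniformly H\"older
logarithm. In other words, the one-sided shift is a full branch Gibbs-Markov map.
So $T$ is modelled by a Young tower with exponential tails.

\subsection{The flow}

For $m\ge0$ and $\eta\in(0,1]$, let $C^{m,\eta}$ be the space of functions
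$g:Q\times S^{d-1}\to\R$ such that $g$ and its first $m$ derivatives along the flow
are $\eta$-H\"older and take the same value before and after a reflection. Let
$\|g\|_{m,\eta}$ be the sum of their H\"older norms. Define $\beta$ as in the
introduction. If there is no horizon, then $\beta$ may be taken to be any number
$\ge2$.

\begin{thm} \label{thm-decay}
Assume (1)--(3). For all $\eps,\eta\in(0,1)$ there exist $C,m\ge1$ such that
\[
|\rho_{f,g}(t)|\le C\|f\|_{0,\eta}\|g\|_{m,\eta}\,t^{-(\beta-\eps)}
\]
for all $f\in C^{0,\eta}$, $g\in C^{m,\eta}$, $t>1$.
\end{thm}

\begin{thm} \label{thm-WIP}
Assume (1)--(3) and that $\beta\ge2$. Let $f:Q\times S^{d-1}\to\R^e$ be H\"older
with mean zero. Then the process $t\mapsto n^{-1/2}\int_0^{nt}f\circ\phi_u\,du$
converges weakly, with respect to $\mu$, to a Brownian motion. For $f(q,v)=v$,
where the process is the rescaled displacement, the covariance matrix is positive
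definite.
\end{thm}

\subsection{Strategy of the proof}

The usual route to a tower for billiards is a growth lemma for unstable
manifolds. We avoid this, and never estimate the boundary of an unstable manifold.

\vspace{-1ex}
\paragraph{Step 1} Two orbits that hit the same cylinders are compared by a
monotone quantity. This is a nonlinear version of the quadratic form of
Wojtkowski~\cite{Wojtkowski}, in the spirit of the convexity used in~\cite{BFK}.
Because the cylinders are disjoint, it grows by a definite factor whenever the
bases span $\R^d$; compare~\cite[Lemma~3.2]{Simanyi04}.

\vspace{-1ex}
\paragraph{Step 2} We cover a wave front by Yomdin charts and weight each chart
by the inverse Jacobian. (Yomdin theory has been used to bound Lebesgue measure
for smooth maps by Burguet~\cite{Burguet20}.) The main new estimate is
Lemma~\ref{lem-one}: a nearly tangential collision {\em reduces} the total weight,
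whatever the lengths of the neighbouring flights. The other collisions increase
it only subexponentially.

\vspace{-1ex}
\paragraph{Step 3} It follows that an event which is exponentially unlikely in
one time window is exponentially unlikely to occupy a given proportion of a long
orbit. We apply this to close approaches to the singularities and, by induction
on $d$, to long runs of collisions whose bases do not span $\R^d$.

\vspace{-1ex}
\paragraph{Step 4} Each collision is certified by a finite window of the
itinerary. At a time that is not straddled by any long window, pasts and futures
can be exchanged freely. This gives the tower. A related passage from words to
towers appears in Climenhaga~\cite{Climenhaga}.

\vspace{-1ex}
\paragraph{Step 5} We exclude approximate eigenfunctions by means of the temporal
distance function, following the ideas of~\cite{Dolgopyat,M09}, and
apply~\cite{BBM}.

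\vspace{1ex}
Throughout, $A$ denotes a large constant that depends only on the table and may
change from line to line. Constants $C$ may depend also on parameters that have
been fixed. The number $\theta$ always lies in $(0,\frac12]$, so that constant
factors can be absorbed in $\theta^{-A}$. Let $d_0>0$ be the least distance between
two cylinders.

\section{Geometry of orbit segments}
\label{sec-geom}

A {\em path} of length $n\ge2$ is a sequence of points $q_j\in\partial\sigma_j$,
$1\le j\le n$, with $\sigma_j\neq\sigma_{j+1}$, that obeys the law of reflection.
That is, writing $q_{j+1}-q_j=\ell_jv_j$ with $\ell_j>0$, $|v_j|=1$, we have
\[
v_j-v_{j-1}=2\la v_j,\bn_j\ra\bn_j,\qquad \la v_j,\bn_j\ra>0 .
\]
The same rule defines $v_0$ and $v_n$. The flights $[q_j,q_{j+1}]$ of a path may
cross other cylinders. If they meet no other cylinder, the path is a {\em segment}.
A path is {\em $\theta$-regular} if $\la v_j,\bn_j\ra\ge\theta$ and
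$\ell_j\le1/\theta$ for all $j$. We write $\pi_j=\pi_{\sigma_j}$ and
\[
w_j=|\pi_jv_j|=|\pi_jv_{j-1}|,\qquad c_j=\la v_j,\bn_j\ra/w_j\in(0,1].
\]
The {\em span} of a path is $L=\sum L_{\sigma_j}$. A segment with span $L$ projects
under $\pi_L$ to a segment in $Q_L$, which we call its {\em projection}. The
numbers $c_j$ are unchanged by projection.

\subsection{Free flights}

Let $h_K(\xi)=\max_{x\in K}\la\xi,x\ra$. Khinchin's transference
theorem~\cite[Chapter~XI.3]{Cassels} states that there is a constant $\kappa_d>0$
with the following property. Let $\Lambda$ be a lattice and $K$ a symmetric convex
body in a Euclidean space of dimension at most $d$. Then
\begin{align} \label{eq-Kh}
x\notin K+\Lambda\quad\Longrightarrow\quad
\dist(\la\xi,x\ra,\Z)>\kappa_d\,h_K(\xi)\enspace\text{for some $\xi\in\Lambda^*$,}
\end{align}
where $\Lambda^*$ is the dual lattice.

\begin{lemma} \label{lem-flight}
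The following hold along every billiard orbit.
\begin{itemize}
\item[(a)] $d_0\le\ell w_j\le Ac_j^{-A}$ for $\ell=\ell_{j-1}$ and for $\ell=\ell_j$.
\item[(b)] For each $j$ there is a vector $\xi$, in a fixed finite set, such that
$|\la\xi,\ell_jv_j\ra|\le A$ and $|\la\xi,\bn_j\ra|\ge1/A$.
\item[(c)] Suppose that a segment has span $L$ and $c_j\ge\theta$ for all $j$. Then
its projection is $\theta^A$-regular. Moreover $d_0\le\ell\,|\pi_Lv|\le\theta^{-A}$ on
every flight adjacent to one of its collisions, and $|\pi_Lv|$ is the same on all
these flights.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b) we drop the index $j$ and work in the base, with the lattice
$\Lambda=\pi\Gamma$. The projected flight avoids the open balls of radius $r$
centred on $p+\Lambda$.

(a) By time reversal it suffices to treat $\ell=\ell_j$. The flight ends at
distance at least $d_0$ from $\sigma$, which gives the lower bound. Let
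$u=\pi v/w$. The point $\pi q-rcu$ has depth at least $rc^2/2$. By the pigeonhole
principle, there is $t\in[r,Ac^{-2d}]$ with $\dist(tu,\Lambda)\le rc^2/4$. Then
$\pi q+(t-rc)u$ lies in one of the open balls, so $\ell w\le t$.

(b) Let $y=\ell\pi v$. By the pigeonhole principle, there is
$s_0\in[1/A,\frac12]$ with $\dist(s_0y,\Lambda)\le r/4$. Hence $\pi q+sy$ is at
distance at least $3r/4$ from $p+\Lambda$ for $|s|\le1/A$. So
$r\bn=\pi q-p$ does not lie in $K+\Lambda$, where $K$ is the
$r/2$-neighbourhood of $[-1/A,1/A]y$. By~\eqref{eq-Kh}, there is
$\xi\in\Lambda^*$ with
\[
\min\{\textstyle\frac12,\,r|\la\xi,\bn\ra|\}>\kappa_d\bigl(|\la\xi,y\ra|/A+r|\xi|/2\bigr).
\]
This vector is nonzero and bounded, and it has the required properties.

(c) For an interval $I$ of collisions with span $L_I$, the number
$s_I=|\pi_{L_I}v|$ is the same on all flights adjacent to collisions in $I$.
Enlarge $I$ to $I'$ by adding a neighbouring collision $i$. Applying (a) at both
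ends of the connecting flight gives $w_i\le\theta^{-A}s_I$. Hence
$s_{I'}\le A(s_I+w_i)\le\theta^{-A}s_I$. As $I$ grows from $\{j\}$ to the whole
segment, $L_I$ changes at most $d$ times. Therefore
$w_j\le|\pi_Lv|\le\theta^{-A}w_j$, and the result follows from~(a).
\end{proof}

Estimates of the next type go back to~\cite{BGW}; see also~\cite{NSV}.

\begin{prop} \label{prop-tail}
$\nu(\ell_0>t)=O(t^{-(\beta+1)})$.
\end{prop}

\begin{proof}
If there is no horizon, then $\ell_0$ is bounded by compactness. Otherwise,
compactness gives $\eps>0$ such that every affine subspace of dimension
$d-\beta+1$ contains a point of depth greater than $\eps$ in some cylinder.
Suppose that $q+[-t,t]v$ meets no cylinder. Let $K$ be the $\eps$-neighbourhood of
$[-t,t]v$. Let $H$ be the annihilator of those $\xi\in\Gamma^*$ with
$h_K(\xi)\le1/(2\kappa_d)$. By~\eqref{eq-Kh}, $H\subset K+\Gamma$, and so
$\dim H\le d-\beta$. Thus there are $\beta$ independent vectors $\xi$, in a fixed
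finite set, with $|\la\xi,v\ra|\le A/t$. The set of such $(q,v)$ has $\mu$-measure
$O(t^{-\beta})$. On the other hand, its measure is at least $t\,\nu(\ell_0>3t)/A$.
\end{proof}

\subsection{Convex fronts}

We recall the linearised dynamics, see for example~\cite{BCST03}. A {\em convex
front} along a path is described by a symmetric matrix $B\ge0$ with $Bv=0$. Its
tangent vectors are $(\delta q,\delta v)=(\zeta,B\zeta)$ with $\zeta\perp v$. Free
flight for time $t$, and a collision, act respectively by
\[
(\zeta,B)\mapsto\bigl((I+tB)\zeta,\,B(I+tB)^{-1}\bigr),\qquad
(\zeta,B)\mapsto(S_j\zeta,\,S_jBS_j+K_j).
\]
Here $S_j$ is the reflection in $\bn_j^\perp$, and
\begin{align} \label{eq-K}
\la K_j\zeta,\zeta\ra=\frac{2w_jc_j}{r_{\sigma_j}}\,
\Bigl|\pi_j\zeta-\frac{\la\zeta,\bn_j\ra}{w_jc_j}\,\pi_jv_j\Bigr|^2 .
\end{align}
So $|\zeta|$ never decreases, and $B\le1/t$ after a flight of length $t$. The
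evolution of $B$ preserves the order on symmetric matrices. If two fronts along
the same path transport $\zeta$ by matrices $X$ and $X'$, then
\begin{align} \label{eq-memory}
B-B'=(X^{-1})^{\sf T}(B-B')_{\rm initial}\,(X')^{-1}.
\end{align}

Write $B_j$ for the matrix just after collision $j$. For fronts along two
$\theta$-regular paths with the same cylinders, the formulas above give
\begin{align} \label{eq-stab}
\|B_j-B_j'\|&\le\|B_{j-1}-B_{j-1}'\|+\theta^{-A}(|q_{j-1}-q_{j-1}'|+|q_j-q_j'|),\\
\label{eq-det}
\Bigl|\log\frac{\det(I+\ell_jB_j)}{\det(I+\ell_j'B_j')}\Bigr|
&\le A(\ell_j\|B_j-B_j'\|+|\ell_j-\ell_j'|).
\end{align}

For a path $x$ of length $n$, let $J(x)=\prod_{j=1}^{n-1}\det(I+\ell_jB_j)$ where
$B_1=0$. Every convex front expands volume along $x$ by at least $J(x)$.
By~\eqref{eq-K}, a segment and its projection have the same value of $J$.

Let $J^\circ(x)$ be the corresponding Jacobian for a point source at $q_1$, taken
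with respect to $v_1$. If $X(t)$ transports the front with $B_1=0$, then the point
source is transported by $X(t)\int_0^tX^{-1}(X^{-1})^{\sf T}$. Since
$\|X^{-1}\|\le1$, we have
\begin{align} \label{eq-point}
J^\circ(x)\le(\ell_1+\dots+\ell_{n-1})^{d-1}J(x).
\end{align}
The endpoints are local coordinates for the paths with given cylinders, and
\begin{align} \label{eq-ends}
d\nu={\rm const}\,\la v_1,\bn_1\ra\la v_n,\bn_n\ra\,J^\circ(x)^{-1}\,dq_1\,dq_n .
\end{align}

\subsection{Comparison of paths}

A {\em companion} of a path $(q_j)$ is a sequence $q_j'\in\sigma_j$ with
$|q_j-q_j'|\le1+\operatorname{diam}\cF$ whose unit directions $v_j'$ satisfy
\[
\la v_j'-v_{j-1}',\,q_j'-q_j\ra\ge0\quad\text{for $1<j<n$.}
\]
By convexity, this inequality holds for any other path with the same cylinders. It
also holds if $(q_j')$ minimises length when each interior point ranges over a
convex subset of $\sigma_j$ containing $q_j$. Define
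\[
\Delta_j=q_j-q_j',\qquad G_j=\la\Delta_j,v_j-v_j'\ra .
\]
Note that $|G_j|\le A$. We have
$\la\ell v-\ell'v',v-v'\ra=\frac12(\ell+\ell')|v-v'|^2$. Also
$\la\Delta_j,\bn_j\ra\ge|\pi_j\Delta_j|^2/(2r_{\sigma_j})$ because
$q_j'\in\sigma_j$. Hence
\begin{align} \label{eq-G}
G_j-G_{j-1}\ge A^{-1}\bigl(|v_{j-1}-v_{j-1}'|^2+\la v_j,\bn_j\ra|\pi_j\Delta_j|^2\bigr).
\end{align}

Let $e$ be the direction of the common perpendicular from $\sigma_j$ to
$\sigma_{j+1}$. It lies in both bases, and $\la v_j,e\ra\ge d_0/\ell_j$. Take the
inner product of $e$ with
$\Delta_{j+1}-\Delta_j=(\ell_j-\ell_j')v_j+\ell_j'(v_j-v_j')$. This bounds
$|\ell_j-\ell_j'|$, and for $\ell_j\le1/\theta$ we obtain
\begin{align} \label{eq-sep}
|\Delta_{j+1}-\Delta_j|\le\theta^{-A}\bigl(|\pi_j\Delta_j|+|\pi_{j+1}\Delta_{j+1}|+|v_j-v_j'|\bigr).
\end{align}

\begin{defn}
An {\em $N$-block} is a $1/N$-regular path of length at most $N$ with span $\R^d$. A
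path of length $n\ge32$ is {\em $N$-hyperbolic} if each subpath of length at least
$n/8$ contains at least $n/N$ disjoint $N$-blocks.
\end{defn}

\begin{lemma} \label{lem-compare}
Consider a path of length $n$ and a companion. Let $1<a<b<n$. For each $N$ there
is a constant $\lambda_N>0$ such that the following hold.
\begin{itemize}
\item[(a)] If the subpath $[a,b]$ is $\theta$-regular with span $\R^d$, then
$|\Delta_j|^2\le((b-a)/\theta)^A(G_b-G_{a-1})$ for $a\le j\le b$.
\item[(b)] Let $[a,b]$ be an $N$-block. If $G_{a-1}\ge0$, then
$G_b\ge e^{\lambda_N}G_{a-1}$. If $G_b\le0$, then $G_{a-1}\le e^{\lambda_N}G_b$. A convex
front along the path is expanded by at least $e^{\lambda_N}$, in all directions,
during the flight after $b$.
\item[(c)] If the path is $\theta$-regular and $N$-hyperbolic, then
$|\Delta_j|\le(n/\theta)^Ae^{-2\lambda_Nn}$ for $j$ in the middle half.
\end{itemize}
\end{lemma}

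\begin{proof}
(a) By~\eqref{eq-G} and~\eqref{eq-sep}, the stated bound holds for the squares of
$|\pi_i\Delta_i|$ and $|\Delta_i-\Delta_j|$, for all $i,j\in[a,b]$. Since the bases
span, $|\Delta_j|\le A\max_i|\pi_i\Delta_j|$.

(b) By (a) and~\eqref{eq-G}, $|G_a|\le N^A(G_b-G_{a-1})$. The first two claims follow
since $G_{a-1}\le G_a\le G_b$. For an infinitesimal variation tangent to a convex
front, $G_j$ becomes $\la\zeta,B_j\zeta\ra\ge0$. So (a) gives $B_b\ge N^{-A}$ on
$v_b^\perp$, and the next flight has length at least $d_0$.

(c) Let $[a,b]$ be the middle half. There are at least $n/N$ blocks on each side of
it. Since $G_j$ is nondecreasing and bounded, (b) shows that $G_b$ and $-G_{a-1}$ are
at most $Ae^{-\lambda_Nn/N}$. Now apply (a) and decrease $\lambda_N$.
\end{proof}

Two paths are {\em $\delta$-close} if they have the same cylinders and
$|q_j-q_j'|\le\delta$ for all $j$. For a set $E$ of segments, let $U_\delta(E)$ be
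the set of paths that are $\delta$-close to a member of $E$. We write
$\nu(U_\delta(E))$ for the measure of the set of their initial points
$(q_1,v_1)\in M$.

\begin{lemma} \label{lem-thick}
Let $x$ be a $\theta$-regular segment of length $n$, and let
$\delta\le(\theta/n)^A$.
\begin{itemize}
\item[(a)] Any $q_1'\in\partial\sigma_1$, $q_n'\in\partial\sigma_n$ within $\delta^3$ of
$q_1$, $q_n$ are the endpoints of a path $\delta$-close to $x$. A path is determined by
its cylinders and its endpoints.
\item[(b)] $\log J$ and $\log J^\circ$ vary by at most $(n/\theta)^A\delta$ on
$U_\delta(x)$. Moreover $\nu(U_\delta(x))\ge\delta^A/J(x)$.
\item[(c)] Let $E$ be any set of $\theta$-regular segments of length $n$, and fix $j$.
Then a path in $U_\delta(E)$ is determined by $(q_j,v_j)$. Hence $\nu(U_\delta(E))$
can be computed at any collision $j$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Minimise length with the given endpoints, over interior points
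$q_j'\in\sigma_j$ with $|q_j'-q_j|\le1$. Sum~\eqref{eq-G} over $j$, and include the
term for the last flight. The left side is
$\la\Delta_n,v_{n-1}-v_{n-1}'\ra-G_1\le4\delta^3$. By~\eqref{eq-sep},
$|\Delta_j|\le n\theta^{-A}\delta^{3/2}\le\delta$. So the constraints
$|q_j'-q_j|\le1$ are inactive, and $v_j'\neq v_{j-1}'$. It follows that
$q_j'\in\partial\sigma_j$ and that the law of reflection holds. For two paths with
equal cylinders and endpoints, the same sum vanishes. So $v_1=v_1'$ and the paths
coincide.

(b) The first statement follows from~\eqref{eq-stab} and~\eqref{eq-det}. The second
then follows from (a), \eqref{eq-point} and~\eqref{eq-ends}.

(c) Suppose that two such paths leave $q_j$ in the same direction and go to different
cylinders. The longer flight crosses the nearer cylinder, to depth at least
$\theta^2/A$. This is impossible because it lies within $\delta$ of a flight of a
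segment. The same argument applies in backward time. Finally, each smooth branch
$(q_j,v_j)\mapsto(q_{j+1},v_{j+1})$ preserves $\nu$.
\end{proof}

\section{Large deviations by reparametrisation}
\label{sec-LD}

\subsection{Yomdin charts}

Write $\|f\|_k=\max_{1\le i\le k}\sup\|D^if\|$. A {\em chart} is a $C^k$ map $\chi$ from
the cube $[0,1]^{d-1}$ to itself with $\|\chi\|_k\le1$. For a linear map $X$ with
singular values $s_1\ge s_2\ge\cdots$, let $\vol X=\prod\max\{1,s_i\}$.

We use two results from semialgebraic geometry. The first is the Yomdin-Gromov
algebraic lemma~\cite{Yomdin87,Gromov,Burguet08}. A compact semialgebraic subset of a
unit cube, of dimension at most $d-1$, is the union of the images of $C$ maps on
$[0,1]^{d-1}$ with $\|\cdot\|_k\le1$. Here $C$ depends only on $k$, the dimensions, and
the number and degrees of the defining polynomials. The second is Yomdin's
quantitative Sard theorem~\cite[Chapter~7]{YC}. Let $p$ be a polynomial map of degree
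at most $k$ on the cube, and let $\lambda_1\ge\lambda_2\ge\dots\ge1$. Then the image of
$\{s_i(Dp)\le\lambda_i\text{ for all }i\}$ is covered by $C\prod\lambda_i$ unit balls,
where $C$ depends only on $k$ and the dimensions.

\begin{lemma} \label{lem-Y}
Let $f$ map the cube into a Euclidean space of dimension at most $2d$, with
$\|f\|_k\le\Lambda$, $\Lambda\ge2$.
\begin{itemize}
\item[(a)] The preimage of a unit ball is covered by the images of
$C_k\Lambda^{d/k}$ charts $\chi$ with $\|f\circ\chi\|_k\le1$.
\item[(b)] The set $\{\vol Df\le V\}$ is covered by the images of
$C_k\Lambda^{d/k}V$ such charts.
\end{itemize}
\end{lemma}

\begin{proof}
Subdivide into cubes of side about $\Lambda^{-1/k}$ and rescale them. On each one, $f$
differs from a Taylor polynomial $p$ by a function bounded in $C^k$. For (a), apply
the algebraic lemma to the part of the graph of $p$ over a ball of bounded radius in
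the target, and subdivide a bounded number of times. For (b), note that
$\vol Dp\le C_kV$ on the given set. Classify the singular values of $Dp$ dyadically.
The Sard theorem covers the image under $p$ by $C_k(\log\Lambda)^dV$ unit balls, and we
treat each ball as in (a).
\end{proof}

\subsection{Pieces and weights}

Fix a source $q_0\in\partial Q$ and consider the orbits leaving it at time $0$. They are
parametrised by $v_0$. Let $t_j$ be the time of collision $j$. Let $h_j$ be the power
of $2$ with $4h_j\le\ell_j<8h_j$, and let $\tau_j$ be the least multiple of $h_j$ with
$\tau_j\ge t_j+h_j$. We describe flight $j$ by
\[
z_j=(x_j,y_j)=(q(\tau_j),\,h_jv_j)\in\R^{2d}.
\]
If the data $\sigma_1,\dots,\sigma_j,h_j,\tau_j$ are frozen, then $z_j$ extends smoothly
to the open set of directions $v_0$ for which a path with these cylinders exists (the
last flight being extended to a line). Let $J_j$ be the Jacobian of $v_0\mapsto x_j$, as
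a map onto a hypersurface.

\begin{defn}
Fix $k\ge1$ and $\eps\ge0$. A {\em piece of stage $j$} is a set $P$ of directions $v_0$
with the following properties. The data $\sigma_1,\dots,\sigma_j,h_j,\tau_j$ of the
billiard orbit are constant on $P$, and $P$ lies in the image of a $C^k$ map $\psi$ on the
cube for which $z_j\circ\psi$ is defined and $\|z_j\circ\psi\|_k\le1$. Its {\em weight} is
\[
W(P)=h_j\,\sup\nolimits_P\,J_j^{-1}(c_1\cdots c_j)^\eps .
\]
\end{defn}

A subset of a piece is a piece. Since $h_j\ge d_0/8$, the change of variables formula gives
\begin{align} \label{eq-mass}
\textstyle\int_P(c_1\cdots c_j)^\eps\,dv_0\le A\,W(P).
\end{align}
For $\Lambda\ge1$, the directions with $\ell_0\le\Lambda$ form a union of pieces of stage
$0$ with total weight at most $C_k\Lambda$. Also $\nu(\ell_0>\Lambda)\le A/\Lambda$.

\begin{lemma} \label{lem-one}
There exists $k_0$ such that the following holds for $k\ge k_0$. Let $P$ be a piece of
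stage $j-1$ and let $\omega\le1$ be a power of $2$. Then
$P\cap\{\omega/2<c_j\le\omega\}$ is a union of pieces of stage $j$ with total weight at
most $C_k\,\omega^{1/2}\,W(P)$.
\end{lemma}

\begin{proof}
Write $(x,y)=z_{j-1}$. We first freeze some discrete data. These are the base of
$\sigma_j$, with projection $\pi$; the vector $\xi$ in Lemma~\ref{lem-flight}(b); the ratio
$b=h_j/h_{j-1}$; and the powers of two $u$, $V$ with
\[
u\le|\pi y|<2u,\qquad V\le J_j/J_{j-1}<2V.
\]
Note that $|\pi y|=h_{j-1}w_j$. By Lemma~\ref{lem-flight}(a) and~\eqref{eq-K}, each of $b$,
$u$, $V$ lies between $\omega^A/A$ and $A\omega^{-A}$, and $u\ge1/A$. So there are at most
$A\log^3(2/\omega)$ choices.

We have $\pi q_j=\pi x+s\pi y$ with $s\in[0,8]$, and $(x,y)$ varies by at most $A$ on $P$.
So $\pi q_j$ lies within $A$ of a fixed line segment of length at most $Au$, and there are
at most $Au$ choices for $\sigma_j$. Given $\sigma_j$, the number $s$ is determined up to
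$A/u$. Hence $t_j$ is determined up to $A/w_j\le Ah_j$, and there are at most $A$ choices
for $\tau_j$. Freeze these too, and let $P'$ be the resulting subset of $P$.

Let $p$, $r$ be the centre and radius of $\sigma_j$. Put $\bar x=\pi x-p$, $\bar y=\pi y$ and
$a=(\tau_j-\tau_{j-1})/h_{j-1}$. Then
\begin{align} \label{eq-step}
x_j=x+ay-2(a-s)\la\bar y,\bn\ra\bn,\qquad y_j=b(y-2\la\bar y,\bn\ra\bn),
\end{align}
where
\[
\bn=\frac{\bar x+s\bar y}r,\qquad s=-\frac{\la\bar x,\bar y\ra+\sqrt g}{|\bar y|^2},\qquad
g=\la\bar x,\bar y\ra^2-|\bar y|^2(|\bar x|^2-r^2).
\]
The quantities $a,b,\bar x,\bar y$ are $O(\omega^{-A})$. The vectors $x,y$ may be much
larger, but they enter~\eqref{eq-step} linearly with constant coefficients. On $P'$ we have
$g=r^2c_j^2|\bar y|^2$, so the functions $|\bar y|^2/u^2$ and $g/(ru\omega)^2$ take values in
$[\frac14,4]$. Apply Lemma~\ref{lem-Y}(a) to this pair of functions and subdivide a bounded
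number of times. We cover $P'$ by $C_k\omega^{-A/k}$ reparametrisations on which both
functions have bounded derivatives and take values in $[\frac18,5]$. On these, $z_j$ is
defined and $\|z_j\|_k\le C_k\omega^{-A}$. The function $\la\xi,y_j\ra$ is bounded by $A$ on
$P'$. Applying Lemma~\ref{lem-Y}(a) again, at the cost of another factor
$C_k\omega^{-A/k}$, we may also suppose that
\begin{align} \label{eq-xi}
\|\la\xi,y_j\ra\|_k\le1 .
\end{align}

We claim that at points of $P'$,
\begin{align} \label{eq-claim}
\vol Dz_j\le AV\omega/(bu).
\end{align}
Let $X:v_{j-1}^\perp\to v_j^\perp$ transport the front from time $\tau_{j-1}$ to time $\tau_j$.
Let $B$ be the matrix of the front at time $\tau_j$. Then $\|X^{-1}\|\le1$, $\det X<2V$ and
$h_jB\le1$. Also $Dx_j=X\,Dx$ and $Dy_j=h_jB\,Dx_j$. Consider the linear functional
$l(\zeta)=\la\xi,h_jBX\zeta\ra$ and the convex body
\[
\Omega=\{\zeta\in v_{j-1}^\perp:|\zeta|\le1,\ |l(\zeta)|\le1\}.
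\]
By~\eqref{eq-xi}, $Dx$ maps the unit ball into $A\Omega$. In addition, $AX\Omega$ contains the
unit ball of $v_j^\perp$. It follows that $\vol Dz_j$ is at most $A$ times the volume of
$X\Omega$. Hence $\vol Dz_j\le AV\min\{1,1/\|l\|\}$.

Now $l(\zeta)=h_j\la\xi,B_j\zeta'\ra$, where $\zeta'$ is the image of $\zeta$ just after the
collision. The map $\zeta\mapsto\zeta'$ does not contract, and $B_j\ge K_j$. So
$\|l\|\ge h_j\la K_j\xi,\xi\ra/|\xi|$. Since $|\la\xi,\bn_j\ra|\ge1/A$, formula~\eqref{eq-K} gives
$\|l\|\ge h_jw_j/(Ac_j)\ge bu/(A\omega)$ when $\omega$ is small. When $\omega$ is not small,
$bu\le A$ by Lemma~\ref{lem-flight}(a). This proves~\eqref{eq-claim}.

By Lemma~\ref{lem-Y}(b), $P'$ is a union of $C_k\omega^{1-A/k}V/(bu)$ pieces of stage $j$. Each
has weight at most $bV^{-1}W(P)$. Summing over the discrete data, the total weight is at most
$C_k\omega^{1-A/k}\log^3(2/\omega)\,W(P)$.
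\end{proof}

\begin{cor} \label{cor-depth}
There is a constant $C_0$ such that $\nu(c_1\cdots c_n<e^{-C_0n})=O(e^{-n})$.
\end{cor}

\begin{proof}
Take $\eps=0$, $k=k_0$. Iterating Lemma~\ref{lem-one} and using~\eqref{eq-mass}, the integral of
$(c_1\cdots c_n)^{-1/4}$ over $\{\ell_0\le e^n\}$ is at most $C^n$. Apply Markov's inequality.
\end{proof}

Lemma~\ref{lem-one} loses a constant factor at every collision. The next lemma avoids this loss
away from tangencies. For a set $E$ of segments with span $L$, let $\bar E$ denote the set of
their projections.

\begin{lemma} \label{lem-many}
For each $\eps\in(0,1)$ there exist $k\ge k_0$ and $C_1$ with the following property. Let $n\ge2$ and
$\delta\le(\theta/n)^{C_1}$. Let $P$ be a piece of stage $j$ on which $z_j$ varies by at most $\delta$.
Let $E$ be the set of segments formed by the collisions $j+1,\dots,j+n$ of the orbits in $P$.
Suppose that they all have span $L$ and that $c_i\ge\theta$ along them. Then $P$ is a union of pieces of
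stage $j+n$ with total weight at most
\[
e^{\eps n}\,\delta^{-A}\,\nu_L(U_\delta(\bar E))\,W(P).
\]
The exponent $A$ is independent of $\eps$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-flight}(c), the members of $\bar E$ are $\theta^A$-regular, and all ratios
$h_i/h_{i'}$ with $j\le i,i'\le j+n$ are at most $\theta^{-A}$. Choose a maximal subset
$\bar E_0\subset\bar E$ of which no two members are $\delta$-close. The sets $U_{\delta/2}(x)$,
$x\in\bar E_0$, are disjoint. These paths start in a ball of radius $\theta^{-A}$ in $L$, so reduction modulo
the lattice is at most $\theta^{-A}$-to-one. By Lemma~\ref{lem-thick}(b,c),
\begin{align} \label{eq-pack}
\textstyle\sum_{x\in\bar E_0}J(x)^{-1}\le\delta^{-A}\,\nu_L(U_\delta(\bar E)).
\end{align}

Fix $x\in\bar E_0$ and a reference orbit in $P$ with projection $x$. Let $P_x\subset P$ consist of the
orbits whose projections are $\delta$-close to $x$. For the moment, define $z_i$ on $P_x$ using the values
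$h_i$, $\tau_i$ of the reference orbit. The motion in $L^\perp$ is uniform. The motion in $L$ follows the
projected segment at constant speed. Hence $z_i$ is within $\delta'=(n/\theta)^A\delta$ of its reference
value for $j\le i\le j+n$.

Split the $n$ steps into groups of $b$ consecutive steps, the last group possibly shorter. Near the
reference orbit, the map~\eqref{eq-step} has first derivative at most $Ac_i^{-A}$, and its derivatives of
order at most $k$ are bounded by $\theta^{-C(k)}$. Here $c_i$ refers to the reference orbit. Compose the maps in
one group, and rescale by $\delta'$ about the reference orbit. If $C_1$ is large in terms of $k$ and $b$, the
resulting map satisfies $\|\cdot\|_k\le\prod Ac_i^{-A}$ on a ball of radius $A$, the product being over the group.

Subdivide the cube so that $\|z_j\|_k\le\delta'$. Apply Lemma~\ref{lem-Y}(a) to $z_i/\delta'$ at the end of
each group, discarding the reparametrisations that miss $P_x$. We cover $P_x$ by at most
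\[
\textstyle\delta^{-d}\,C_k^{\,n/b+1}\prod_{i=j+1}^{j+n}(Ac_i^{-A})^{d/k}
\]
reparametrisations with $\|z_{j+n}\|_k\le\delta'$. Choosing first $k$, then $b$, then $C_1$ large, this
number is at most $\delta^{-A}e^{\eps n}\prod c_i^{-\eps}$.

Finally, the true values of $(h_{j+n},\tau_{j+n})$ range over at most $\theta^{-A}$ possibilities on $P_x$.
Each of them changes $z_{j+n}$ by a linear map of norm at most $\theta^{-A}$, so we obtain pieces of stage
$j+n$. On $P_x$ we have $J_{j+n}/J_j\ge J(x)/2$, and $\prod c_i$ is within a factor $2$ of its reference
value. So each piece has weight at most $\theta^{-A}J(x)^{-1}\prod c_i^\eps\;W(P)$. Now sum over $x$
using~\eqref{eq-pack}.
\end{proof}

\subsection{Rare families of segments}

\begin{defn}
Let $E$ be a $\Gamma$-invariant family of segments, of various lengths. We say that $E$ is {\em $\eta$-rare}
if there exists $n_0$ for which the $\nu$-measure of the following event decays exponentially in $n$: there are
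disjoint intervals in $[1,n]$, each of length at least $n_0$ and with total length at least $\eta n$, on
each of which the orbit segment belongs to $E$. We say that $E$ is {\em rare} if it is $\eta$-rare for all
$\eta>0$.
\end{defn}

The union of an $\eta$-rare family and an $\eta'$-rare family is $(\eta+\eta')$-rare.

A set of segments with span $L$ is {\em $\delta$-coherent} if their projections start in a common unit ball
and there is a function $a:[0,\infty)\to L^\perp$ with the following property. If $\bar q(l)$ is the projection
of one of the segments, parametrised by arclength, then $\bar q(l)+a(l)$ never has depth greater than
$\sqrt\delta$ in any cylinder.

\begin{prop} \label{prop-rare}
There is a constant $A_0$ such that the following hold for all $\kappa>0$.
\begin{itemize}
\item[(a)] The family of segments containing a collision with $c_j<e^{-\kappa n}$, where $n$ is the length of
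the segment, is rare.
\item[(b)] Let $E$ be a family of segments with span $L$. Suppose that for all large $n$, with
$\delta=e^{-\kappa n}$, every $\delta$-coherent set $E'\subset E$ of segments of length $n$ satisfies
$\nu_L(U_\delta(\bar E'))\le\delta^{A_0}$. Then $E$ is rare.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\eta>0$. Let $\eps>0$ be small in terms of $\eta$ and $\kappa$, and take $k$, $C_1$ from
Lemma~\ref{lem-many}. The two parts are proved by the same computation. In proving (b) we may use (a) to
remove from $E$ those segments, of length $n'$ say, that contain a collision with
$c_j<e^{-\kappa n'/(2C_1)}$.

Consider collisions $1,\dots,n$. Outside a set of exponentially small measure, $\ell_0\le e^{\eps n}$ and
$c_1\cdots c_n\ge e^{-C_0n}$. Let $\theta_l=\theta_0^{2^l}$ for $1\le l\le p$, and let $N_l$ be the number
of $j\le n$ with $c_j<\theta_l$. Then $\sum_lN_l\log(1/\theta_l)\le2C_0n$. So for some $l$,
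\begin{align} \label{eq-pigeon}
N_l\log(1/\theta_l)\le2C_0n/p .
\end{align}
Freeze this $l$. In case (b), freeze the intervals on which the segment belongs to $E$. Call a collision
outside these intervals {\em deep} if $c_j<\theta_l$, and freeze the set of deep collisions. The remaining
collisions form at most $N_l+n/n_0+1$ stretches. We pass from stage $0$ to stage $n$, recording the factors by
which the total weight is multiplied.

A deep collision, or a stretch of length one, costs a factor $C$ by Lemma~\ref{lem-one}. This remains true
if an extra factor $c_j^{-1/4}$ is inserted.

For a stretch of length $n'\ge2$, take $\delta=(\theta_l/n')^{C_1}$. Split each piece into $\delta^{-A}$ parts
as required by Lemma~\ref{lem-many}, and use $\nu_L\le1$. The cost is at most
$Ce^{2\eps n'}\theta_l^{-AC_1}$.

For an interval of length $n'$ in case (b), take $\delta=e^{-\kappa n'}$ and $\theta=e^{-\kappa n'/(2C_1)}$.
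Split each piece as before, and also according to the next cylinder. The resulting sets of segments are
$\delta$-coherent. Indeed, let $t(l)$ be the time at which the projection of a reference orbit has arclength
parameter $l$, and let $a(l)$ be the $L^\perp$-component of the reference orbit at that time, both extended
linearly in $l$. Every orbit in the set is within $(n'/\theta)^A\delta\le\sqrt\delta$ of $\bar q(l)+a(l)$ at
time $t(l)$, and it lies in the table. So the interval costs at most
$e^{\eps n'}\delta^{A_0-A}\le e^{(\eps-\kappa)n'}$, provided $A_0\ge A+1$.

Choose $p$ so that $2AC_1C_0/p\le\eps$. By~\eqref{eq-pigeon}, $\theta_l^{-AC_1N_l}\le e^{\eps n}$. Next choose
$\theta_0$ so small that $C^{N_l}$, multiplied by the number of possible sets of deep collisions, is
$O(e^{\eps n})$. Finally choose $n_0$ so large that $e^{-\kappa n_0}<\theta_p$, and that
$(C\theta_p^{-AC_1})^{n/n_0}$, multiplied by the number of possible sets of intervals, is $O(e^{\eps n})$.

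In case (a), the product of $c_j^{-1/4}$ over the deep collisions is at least $e^{\kappa\eta n/4}$. In case (b),
the intervals contribute $e^{-\kappa\eta n}$. By~\eqref{eq-mass}, in both cases the event has measure
$O(e^{(7+C_0)\eps n-\kappa\eta n/4})$, uniformly in the source $q_0$. This is exponentially small.
\end{proof}

\section{Hyperbolicity and distance from the singularities}
\label{sec-good}

We prove Theorem~\ref{thm-tower} by induction on $d$. So assume that it holds for the tables $Q_L$ with
$L\neq\R^d$. (If every base is $\R^d$, there is nothing to assume.) The induction hypothesis is used only
through the next result, which is proved in Subsection~\ref{sec-target}.

\begin{prop} \label{prop-target}
Let $Q$ be a table satisfying (1), (2) and the conclusion of Theorem~\ref{thm-tower}. Let $\Lambda,\eps>0$. Let
$O_t\subset\R^d$, $t\ge0$, be sets disjoint from the cylinders, such that every ball of radius $\Lambda$ contains
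a ball of radius $\eps$ lying in $O_t$. Consider the orbits that start in a given ball of radius $2$ and satisfy
$q(t)\notin O_t$ up to the $n$'th collision. Their $\nu$-measure is at most $Ce^{-\lambda n}$, where
$C,\lambda>0$ depend only on $Q$, $\Lambda$, $\eps$.
\end{prop}

Fix cells for each table $Q_L$. The {\em margin} of collision $j$ of a segment is the minimum of two numbers:
the distance from $q_j$ to the walls, and the distance from $[q_j,q_{j+1}]$ to the cylinders other than
$\sigma_j$, $\sigma_{j+1}$. For a segment with span $L$, the terms margin and $N$-hyperbolic refer to its projection
in $Q_L$. Let $E_L$ be the family of all segments with span $L$.

\begin{lemma} \label{lem-margin}
Fix a span $L$, and $N,\kappa>0$. Consider the $N$-hyperbolic segments in $E_L$, of length $n$ say, that have a margin
smaller than $e^{-\kappa n}$ in the middle half. They form a rare family.
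\end{lemma}

\begin{proof}
We may suppose that $\kappa\le\lambda_N$. Let $\delta=e^{-\kappa n/(4A_0)}$. By Proposition~\ref{prop-rare}(a) and
Lemma~\ref{lem-flight}(c), we may restrict to segments whose projections are $\theta$-regular, where
$\theta=e^{-\kappa'n}$ and $\kappa'$ is as small as we wish. Let $E$ be the set of these segments of length $n$.

By Lemma~\ref{lem-compare}(c), a path in $U_\delta(\bar E)$ is within $e^{-\kappa n}$ of a member of $\bar E$ on the
middle half. Put $s=2e^{-\kappa n}$. Then for some $j$, one of two things happens. Either $q_j$ is within $s$ of a wall;
this has measure at most $As^{1/2}$. Or else the flight from $q_j$ has maximal depth in $[-As,As]$ in a third
cylinder $\sigma$. In that case the maximum is attained in the interior of the flight. So
$|\,l\sin\alpha-r_\sigma|\le As$, where $l=|p_\sigma-\pi_\sigma q_j|\ge r_\sigma+d_0$ and $\alpha$ is the angle between
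$\pi_\sigma v_j$ and $p_\sigma-\pi_\sigma q_j$. For given $q_j$ and $\sigma$, this confines $v_j$ to a set of measure $As$. There
are at most $\theta^{-A}$ choices for $\sigma$.

By Lemma~\ref{lem-thick}(c), $\nu_L(U_\delta(\bar E))\le n\theta^{-A}s^{1/2}$. For $\kappa'$ small and $n$ large, this is at
most $\delta^{A_0}$. Apply Proposition~\ref{prop-rare}(b).
\end{proof}

\begin{lemma} \label{lem-span}
Let $L$ be a span.
\begin{itemize}
\item[(a)] For each $\eta>0$, there exists $N$ such that the segments in $E_L$ that are not $N$-hyperbolic form an
$\eta$-rare family.
\item[(b)] If $L\neq\R^d$, then $E_L$ is rare.
\end{itemize}
\end{lemma}

\begin{proof}
By induction on $\dim L$, we may assume that $E_{L'}$ is rare for every span $L'\subsetneq L$.

(a) The union of these families is $\eta/100$-rare, with some threshold length $n_1\ge2$. Choose $\theta$ so that
$n_1C_0/\log(1/\theta)\le\eta/100$. Call a run of $n_1$ collisions {\em bad} if its span is a proper subspace of $L$ or if it
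contains a collision with $c_j<\theta$. By Corollary~\ref{cor-depth}, outside an exponentially small set, disjoint bad runs
cover at most $\eta n/50$ of $[1,n]$. Choose $N\ge32n_1$ so large that every run in a member of $E_L$ that is not bad projects to
an $N$-block. This is possible by Lemma~\ref{lem-flight}(c). If a long segment in $E_L$ is not $N$-hyperbolic, then disjoint bad
runs cover at least $1/32$ of it. This proves (a).

(b) By condition (3) and compactness of the torus, there exist $\Lambda,\eps>0$ with the following property. For every
$q\in\R^d$ there is $y\in L$, $|y|\le\Lambda-\eps$, such that $q+y$ has depth at least $2\eps$ in a cylinder whose base is not
contained in $L$. Let $\lambda$ be the rate in Proposition~\ref{prop-target} for $Q_L$, $\Lambda$, $\eps$, and let
$\kappa=\lambda/(4A_0)$.

Let $E$ consist of the segments in $E_L$, of length $n$ say, whose margins are all at least $e^{-\kappa n}$. Put
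$\delta=e^{-2\kappa n}$. Let $E'\subset E$ be $\delta$-coherent, with function $a$. Define $O_l$ to be the set of $y\in L$ for which
$y+a(l)$ has depth at least $\eps$ in a cylinder whose base is not contained in $L$. By (1), these sets are disjoint from the
cylinders of $Q_L$, so Proposition~\ref{prop-target} applies to them. The paths in $U_\delta(\bar E')$ are segments in $Q_L$, because
$\delta$ is smaller than the margins. For large $n$ they avoid the moving set $O_l$ up to their penultimate collision, because
$An\delta+\sqrt\delta<\eps$. Hence $\nu_L(U_\delta(\bar E'))\le Ce^{-\lambda n}\le\delta^{A_0}$. By
Proposition~\ref{prop-rare}(b), $E$ is rare.

Now fix $\eta$, and take $N$ from (a). A long $N$-hyperbolic segment in $E_L$ either belongs to the family in
Lemma~\ref{lem-margin} with exponent $\kappa/3$, or has its middle half in $E$. Both possibilities define rare families. Hence $E_L$
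is $2\eta$-rare.
\end{proof}

Call a segment of length $n$ {\em $(N,\kappa)$-good} if it has span $\R^d$, is $N$-hyperbolic and $e^{-\kappa n}$-regular, and has margins at
least $e^{-\kappa n}$ in the middle half. Combining the last two lemmas with Proposition~\ref{prop-rare}(a) and
Lemma~\ref{lem-flight}(c), we obtain:

\begin{cor} \label{cor-good}
There exists $N$ such that for every $\kappa>0$, the segments that are not $(N,\kappa)$-good form a $\frac12$-rare family. \qed
\end{cor}

\section{Construction of the tower}
\label{sec-tower}

In this section we complete the proof of Theorem~\ref{thm-tower}. Fix $N$ as in Corollary~\ref{cor-good}. The letter $\lambda$ now denotes
positive constants that depend only on the table and $N$. We take $\kappa$ small compared with all of them, and then fix a large integer
$m_*$. Constants $C$ may depend on $\kappa$ and $m_*$.

\subsection{Certified words and cuts}

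A {\em tile} is a nonempty intersection of a cylinder with a cell. Tiles are compact and convex. A {\em word} is a sequence of tiles, and the word
of an orbit lists the tiles containing the points $q_j$. (We ignore the null set of orbits that have a tangency or a collision on a wall.) A word of
length $2m+1$, where $m\ge m_*$, is {\em certified} if it is the word of some $(N,\kappa)$-good segment.

Given a bi-infinite word, let $m_j\in[m_*,\infty]$ be the least $m$ for which the subword on $[j-m,j+m]$ is certified. We say that $i$ is a {\em cut} if
\[
m_j\le\max\{m_*,|j-i|\}\quad\text{for all $j\in\Z$.}
\]
The {\em state} at a cut $i$ is the subword on $[i-m_*,i+m_*]$, modulo $\Gamma$. This subword is certified, so its flights are bounded. Hence there are
finitely many states.

\begin{lemma} \label{lem-cut}
The $\nu$-measure of the set of orbits with no cut in $[1,n]$ decays exponentially.
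\end{lemma}

\begin{proof}
If $i$ is not a cut, then it lies in a window $[j-m,j+m]$, with $m=\max\{m_*,|j-i|\}$, on which the word is not certified. The orbit segment on this window is
not good. Choose such a window for each $i\in[1,n]$. Their union is an interval $I\supset[1,n]$, and a disjoint subfamily covers at least half of $I$. Apply
Corollary~\ref{cor-good} and sum over $I$.
\end{proof}

\begin{lemma} \label{lem-realise}
A bi-infinite word with a cut at $0$ is the word of a unique orbit. This orbit is $C^{-1}e^{-2\kappa n}$-regular on $[-n,n]$, and its margins there are at least
$C^{-1}e^{-2\kappa n}$. Each of $[0,n]$ and $[-n,0]$ contains at least $\alpha n-C$ disjoint $2N$-blocks, where $\alpha=1/(4N)$.
\end{lemma}

\begin{proof}
Minimise length over the tiles on $[-n,n]$, and let $n\to\infty$ along a subsequence. On the window of radius $m_j$ about $j$, the limit is a companion of a good
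segment of length $n'=2m_j+1$. By Lemma~\ref{lem-compare}(c), it is within $e^{-\lambda n'}$ of that segment on the middle half. This is much smaller than
$e^{-\kappa n'}$. So on the middle quarter, the points $q_i$ do not lie on walls and $v_i\neq v_{i-1}$. Therefore $q_i\in\partial\sigma_i$ and the law of reflection
holds. The margins and the regularity there are at least half those of the good segment, and there are at least $n'/N$ disjoint $2N$-blocks.

Since $j$ is arbitrary, the limit is an orbit with the stated regularity and margins. The windows centred in $[m_*,n/2]$ lie in $[0,n]$. A disjoint subfamily has total
length at least $n/4-C$, and this gives the blocks. For two orbits with the same word, $G_j$ is bounded. By Lemma~\ref{lem-compare}(b) it vanishes identically, and by
Lemma~\ref{lem-compare}(a) the orbits coincide.
\end{proof}

\begin{lemma} \label{lem-contract}
Consider two orbits with a cut at $0$.
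\begin{itemize}
\item[(a)] Suppose that their words agree on $[-m_*,\infty)$. Then $|q_j-q_j'|\le Ce^{-\lambda j}$ for $j\ge0$. For any convex fronts along the two orbits that start at
an earlier collision than $0$, we have $\|B_j-B_j'\|\le Ce^{-\lambda j}$ for $j\ge0$.
\item[(b)] Suppose that their words agree on $(-\infty,m_*]$. Then $|q_j-q_j'|\le Ce^{-\lambda|j|}$ for $j\le0$. For the fronts with point sources $q_{-n}$, $q_{-n}'$,
we have $\|B_j-B_j'\|\le Ce^{-\lambda|j|}$ for $-n<j\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $G_j$ is bounded and there are infinitely many blocks, Lemma~\ref{lem-compare}(b) shows that $G_j\le0$, and then that $|G_j|\le Ce^{-\lambda j}$. For large $j$, the
interval $[j,2j/\alpha]$ contains a block. Applying Lemma~\ref{lem-compare}(a) on this interval gives the bound on $|q_j-q_j'|$, since $\kappa$ is small.

Let $i=[\alpha j/2]$. Let $\tilde B$ be the front along the first orbit with $\tilde B_i=\Pi B_i'\Pi$, where $\Pi$ is the orthogonal projection onto $v_i^\perp$.
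By~\eqref{eq-stab}, $\|\tilde B_j-B_j'\|\le Ce^{-\lambda i}$. The interval $[i,j]$ contains at least $\alpha j/2-C$ blocks. By~\eqref{eq-memory} and
Lemma~\ref{lem-compare}(b), $\|\tilde B_j-B_j\|\le Ce^{A\kappa j}e^{-\lambda j}$.

(b) The bound on $|q_j-q_j'|$ is proved in the same way, now with $G_j\ge0$. The bound on $\|B_j-B_j'\|$ follows by summing~\eqref{eq-stab}.
\end{proof}

\subsection{Product structure}

Let $X_\omega\subset M$ be the set of orbits with a cut at $0$ in state $\omega$. The conditions on $m_j$ for $j\ge0$ involve only the word on $[-m_*,\infty)$. Those for $j\le0$ involve only
the word on $(-\infty,m_*]$. By Lemma~\ref{lem-realise}, $X_\omega$ is therefore the product of a set of pasts and a set of futures. For $x,x'\in X_\omega$, let $[x,x']$ be the orbit with
the past of $x$ and the future of $x'$.

\begin{lemma} \label{lem-product}
Let $P_1,P_2$ be measurable sets of pasts for $X_\omega$. Let $H_1,H_2$ be measurable sets of futures that all have a cut at $i\ge0$ and all agree up to $i+m_*$. Then
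\[
\nu(P_1\times H_1)\,\nu(P_2\times H_2)\le\exp(Ce^{-\lambda i})\,\nu(P_1\times H_2)\,\nu(P_2\times H_1).
\]
\end{lemma}

\begin{proof}
Let $x\in P_1\times H_1$ and $x'\in P_2\times H_2$. Write $\Sigma(x,x')=(y,y')=([x,x'],[x',x])$. Let $p_n$ be the density~\eqref{eq-ends} for the segment $[-n,n]$. We claim that
\begin{align} \label{eq-cross}
\Bigl|\log\frac{p_n(y)\,p_n(y')}{p_n(x)\,p_n(x')}\Bigr|\le Ce^{-\lambda i}\quad\text{for $n>i$.}
\end{align}
Apart from factors at the two ends, $1/p_n$ is the product of the numbers $\det(I+\ell_jB_j)$. For $j\le i/2$, compare $x$ with $y$ and $x'$ with $y'$, using
Lemma~\ref{lem-contract}(b) at the cut $i$. For $j>i/2$, compare $x$ with $y'$ and $x'$ with $y$, using Lemma~\ref{lem-contract}(a) at the cut $0$. By~\eqref{eq-det}, the logarithms of
the $j$'th factors differ by at most $Ce^{-\lambda(i-j)}$ and $Ce^{-\lambda j}$ respectively. The factors at the ends satisfy the same bounds. Summing gives~\eqref{eq-cross}.

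Now approximate $\Sigma$ by exchanging endpoints. The endpoints of $y$ on $[-n,n]$ are within $Ce^{-\lambda n}$ of $q_{-n}(x)$ and $q_n(x')$. By Lemma~\ref{lem-thick}(a), there is a path
$y_n$ with exactly these endpoints that is $Ce^{-\lambda n/3}$-close to $y$. Define $y_n'$ similarly. Let $\Sigma_n(x,x')\in M\times M$ be the pair $(y_n,y_n')$ at collision $0$. Then
$\Sigma_n\to\Sigma$ uniformly. By Lemma~\ref{lem-thick}(a,c), $\Sigma_n$ is injective. When the cylinders are fixed, $\Sigma_n$ is a permutation of the endpoint coordinates. So
by~\eqref{eq-cross} and Lemma~\ref{lem-thick}(b), its Jacobian with respect to $\nu^2=\nu\times\nu$ is at least $\exp(-Ce^{-\lambda i})-o(1)$.

Let $K$ be a compact subset of the domain on which $\Sigma$ is continuous. Every neighbourhood of $\Sigma K$ contains $\Sigma_nK$ for large $n$. Hence
$\nu^2(\Sigma K)\ge\exp(-Ce^{-\lambda i})\,\nu^2(K)$. The result follows from Lusin's theorem.
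\end{proof}

\begin{pfof}{Theorem~\ref{thm-tower}}
If $i<i'$ are consecutive cuts, call the word on $[i-m_*,i'+m_*]$, modulo $\Gamma$, an {\em edge}. For $i\le j\le i'$, the window of radius $m_j$ about $j$ lies within the edge, so the edge
determines $m_j$. It follows that any bi-infinite concatenation of edges with matching states has cuts exactly at the junctions. By Lemma~\ref{lem-realise}, it is the word of a unique orbit.

By Lemma~\ref{lem-cut}, $\nu(X_\omega)>0$ for some state $\omega$. Let $\cA$ be the set of those finite concatenations of edges that go from $\omega$ to $\omega$, do not visit $\omega$ in between,
and occur with positive measure. Let $Y\subset X_\omega$ be the set of orbits corresponding to $\cA^\Z$. By Poincar\'e recurrence, $Y$ has full measure in $X_\omega$. The first return map to $Y$ is
the shift. Property (T2) is Lemma~\ref{lem-product}. For (T3), compare $y$ and $y'$ with $[y,y']$ using Lemma~\ref{lem-contract}.

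It remains to estimate $R$. Discard the states of measure zero. By Lemma~\ref{lem-product} with $i=0$, the law of the future at a cut, conditioned on the entire past, is within a constant factor of
its law conditioned on the state. So by Lemma~\ref{lem-cut}, the length of the next edge has a uniform conditional exponential tail. By ergodicity, each of the finitely many states leads to $\omega$
with positive probability. So the number of edges before the return to $\omega$ also has an exponential tail. If $R>n$, then either more than $\eps n$ edges are needed, or the first $[\eps n]$ edges have
total length greater than $n$. For small $\eps$, both events have exponentially small measure.
\end{pfof}

\section{Statistical properties of the flow}
\label{sec-flow}

In this section, $Q$ is any table for which Theorem~\ref{thm-tower} has been established by the construction above. Define the roof function $\varphi=\sum_{j=0}^{R-1}\ell_j$ on $Y$. By (T3),
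$|\varphi(y)-\varphi(y')|\le C\gamma^s$ if $y$, $y'$ have the same letters for $|i|\le s$. By (T1) and Proposition~\ref{prop-tail}, taking $n=[C\log t]$,
\begin{align} \label{eq-roof}
\nu(\varphi>t)\le\nu(R>n)+n\,\nu(\ell_0>t/n)=O\bigl((\log t)^{\beta+2}\,t^{-(\beta+1)}\bigr).
\end{align}

\subsection{Displacement and temporal distance}

\begin{lemma} \label{lem-k}
The vectors $\bk(a)$, $a\in\cA$, generate $\Gamma$ as a semigroup.
\end{lemma}

\begin{proof}
Suppose that they lie in a proper subgroup. Then they lie in a proper sublattice $\Gamma'$ of finite index. For the billiard on $\R^d/\Gamma'$, no orbit passes from one lift of $Y$ to another. This contradicts
Sim\'anyi's theorem. So they generate $\Gamma$ as a group. Since $\int v\,d\mu=0$, the function $\bk(a_0)$ has mean zero on $Y$. Hence the vectors $\bk(a)$ lie in no closed half-space, and finitely many of them
contain $0$ in the interior of their convex hull. So for each $a$, the semigroup contains a positive integer multiple of $-\bk(a)$, and therefore $-\bk(a)$ itself.
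\end{proof}

The {\em temporal distance} between $y,y'\in Y$ is
\[
\textstyle\cD(y,y')=\sum_{i\in\Z}\bigl\{\varphi(F^iy)+\varphi(F^iy')-\varphi(F^i[y,y'])-\varphi(F^i[y',y])\bigr\}.
\]
Its nondegeneracy for contact flows is discussed in~\cite[Section~8.4]{BBM}. We include a proof of the version that we need.

\begin{lemma} \label{lem-D}
There is a finite set $\cA_0\subset\cA$ such that for every sufficiently small $\delta>0$, there exist $y,y'\in\cA_0^\Z$ with $\delta^3\le|\cD(y,y')|\le\delta$.
\end{lemma}

\begin{proof}
Let $\cA_0=\{R\le b\}$ and $Z=\cA_0^\Z$. By Lemma~\ref{lem-realise}, $\cA_0$ is finite and $F$ extends to a smooth symplectic map near the compact set $Z$. The derivatives of $F^{\pm1}$ there are at most
$e^{Cb^2}$. By Lemma~\ref{lem-compare}(b), $Z$ is a hyperbolic set. Its unstable space $E^u$ is the limit of the fronts with sources in the distant past, and $E^s$ is obtained by time reversal. By
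Lemma~\ref{lem-contract}, after increasing $\gamma$ independently of $b$, these spaces vary by $O(\gamma^s)$ among points with the same letters for $|i|\le s$.

For small $\delta$, points of $Z$ within $2\delta$ of each other have the same letters for $|i|\le s$, where $s=[\log(1/\delta)/(C'b^2)]$ and $C'$ is a large constant independent of $b$. For such points, $\cD(y,y')$ is,
up to sign, the integral of $\la v,dq\ra$ around a quadrilateral of stable and unstable arcs with vertices $y$, $[y,y']$, $y'$, $[y',y]$. This follows from
$d\ell_j=\la v_{j+1},dq_{j+1}\ra-\la v_j,dq_j\ra$; compare~\cite[Lemma~3.2]{Katok}. The sides have length $O(\delta)$ and bounded curvature. By Stokes' theorem,
\[
\pm\cD(y,y')=\Theta_y(y'-y)+O(\gamma^s\delta^2+\delta^3).
\]
Here we use local coordinates, and $\Theta_y(\zeta)$ is the symplectic product of the components of $\zeta$ in $E^u(y)$ and $E^s(y)$. It is a uniformly nondegenerate quadratic form.

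Let $Z'$ be the set of points in $Y$ whose letters lie in $\cA_0$ for $|i|\le C\log(1/\delta)$. By (T3), $Z'$ lies within $\delta^2$ of $Z$. By (T1) and (T2), the conditional probability that the next letter is not in $\cA_0$ is
at most $C\gamma^b$. So $\nu(Z')\ge C^{-1}\exp(-C\gamma^bb^2s)\ge C^{-1}\gamma^{s/5}$ if $b$ is large. Hence $Z'$ has relative measure at least ${\rm const}\,\gamma^{s/5}$ in the ball of radius $\delta$ about some $y\in Z$.
The part of this ball where $|\Theta_y|\le\gamma^{s/2}\delta^2$ has relative measure $O(\gamma^{s/4})$. Since $\delta\le\gamma^s$, there exists $y'\in Z$ within $2\delta$ of $y$ with
$|\Theta_y(y'-y)|\ge\frac12\gamma^{s/2}\delta^2$. Then $\delta^3\le|\cD(y,y')|\le\delta$ for small $\delta$.
\end{proof}

\subsection{Moving targets}
\label{sec-target}

\begin{pfof}{Proposition~\ref{prop-target}}
In this proof, words are formed from letters in $\cA$. We construct finitely many words that steer an orbit to prescribed places at a common time.

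Let $\eps'=\eps/20$. By Lemma~\ref{lem-D}, choose $y,y'$ so that $\cD=\cD(y,y')$ satisfies $0<|\cD|<\eps'$. Choose $s$ so that $\gamma^{s/2}$ is very small compared with $|\cD|$. Fix a word $e$ of length $2s$, and call its
midpoint a {\em mark}. By (T3), the letters on one side of an occurrence of $e$ have an effect $O(\gamma^s)$ on times and positions on the other side of the mark, measured from the mark.

Let $p_1,\dots,p_l$ be points outside the cylinders that are $\eps'$-dense in the part of the table within distance $\Lambda$ of the origin. By ergodicity, some orbit in $Y$ passes within $\eps'$ of $p_i$ modulo $\Gamma$. Take a
long subword around this passage, and prefix it by letters that correct the lattice displacement, using Lemma~\ref{lem-k}. We obtain a word $u_i$ and a number $t_i$ with the following property. Every orbit that follows $eu_i$, with
the mark in the cell $\cF$, is within $3\eps'$ of $p_i$ at time $t_i$ after the mark.

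Next we equalise the times $t_i$. Let $g,g'$ be the last $s$ letters of the pasts of $y,y'$, and let $h,h'$ be the first $s$ letters of their futures. The words
\[
U=gh\,e\,g'h'e,\qquad U'=gh'e\,g'h\,e
\]
have the same displacement. Replacing $U$ by $U'$ changes the total duration by $-\cD+O(\gamma^{s/2})$. To see this, split the sum of $\varphi$ at the midpoints of the displayed subwords; only the junctions between $g,g'$ and $h,h'$
contribute differently. So the concatenations of $b$ words from $\{U,U'\}$ have a common displacement, and their durations are $2\eps'$-dense in an interval of length $b|\cD|/2$. For large $b$, we can therefore choose such concatenations
$U_i$, a time $t_*$, and $k_*\in\Gamma$, with the following property. If an orbit follows $V_i=eU_iu_i$, with the first mark in the cell $\cF+k$ at time $t$, then it is within $10\eps'$ of $k+k_*+p_i$ at time $t+t_*$. After lengthening
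$u_i$, this time occurs before the end of $V_i$.

Now condition on the initial cell, on the position of the initial collision within its letter, and on all letters up to some return to $Y$. If $e$ comes next, then the cell $\cF+k$ of its mark is determined, and the time of the mark is
within $\eps'$ of a determined value $t$. By the assumption on $O_{t+t_*}$, there is an $i$ such that every orbit continuing with $V_i$ lies in $O_{t+t_*}$ at time $t+t_*$. By (T2), the conditional probability of continuing with $V_i$ is
bounded below. Hence the probability of avoiding the targets during $j$ returns decays exponentially in $j$. By (T1) and (T2), $n$ collisions include at least $n/C$ returns outside a set of exponentially small measure.
\end{pfof}

This closes the induction begun in Section~\ref{sec-good}. So Theorem~\ref{thm-tower} holds in every dimension.

\subsection{Proof of Theorem~\ref{thm-decay}}

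We recall the result of B\'alint, Butterley \& Melbourne~\cite[Theorem~3.2]{BBM}, in the special case that we need. Let $F$ be a two-sided full shift with an invariant probability measure whose one-sided factor $\bar F$ is Gibbs-Markov. Use
symbolic metrics with parameter $\gamma$. Let $\bar\varphi$ be a roof function that depends only on the future, is bounded away from zero, and is uniformly Lipschitz on the sets where $a_0$ is fixed. Suppose that the measure of
$\{\bar\varphi>t\}$ is $O(t^{-(\beta'+1)})$ with $\beta'>0$.

For a finite set $\cA_0$ of letters, one says that there are {\em approximate eigenfunctions} on $\cA_0^\N$ if the following holds. There are arbitrarily large $\alpha_1$, $\alpha_2$, a constant $C$, and a sequence of real numbers $b$ with
$|b|\to\infty$, each with a phase $\psi$ and a function $u$ of modulus one and Lipschitz constant at most $C|b|$, such that
\begin{align} \label{eq-approx}
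|e^{ib\bar\varphi_n}\,u\circ\bar F^n-e^{i\psi}u|\le C|b|^{-\alpha_1}\quad\text{on $\cA_0^\N$}.
\end{align}
Here $n=[\alpha_2\ln|b|]$ and $\bar\varphi_n$ is the Birkhoff sum. The theorem states that if there are no approximate eigenfunctions for some $\cA_0$, then there exists $m$ such that the suspension flow satisfies
$|\rho_{f,g}(t)|\le C\|f\|\,\|g\|\,t^{-\beta'}$. The observable $f$ is required to be bounded, Lipschitz in the base variable and H\"older in the flow variable. The observable $g$ and its first $m$ derivatives along the flow are required to be
bounded and Lipschitz in the base variable. The norms are the corresponding ones.

To apply this, fix a past, and let $y^*$ be obtained from $y$ by substituting this past. Define
\[
\textstyle\chi(y)=\sum_{i\ge0}\{\varphi(F^iy)-\varphi(F^iy^*)\},\qquad\bar\varphi=\varphi-\chi+\chi\circ F .
\]
Then $\chi$ is bounded and $\bar\varphi$ depends only on the future. After replacing $\gamma$ by $\gamma^{1/2}$, both functions are uniformly Lipschitz on the sets where $a_0$ is fixed. Passing to a fixed iterate of $F$, we may suppose that
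$\inf\bar\varphi>0$. By~\eqref{eq-roof}, the tail condition holds with $\beta'=\beta-\eps$.

The map $(y,u)\mapsto\phi_{u+\chi(y)}\,y$ is a measure-preserving semiconjugacy from the suspension to the billiard flow. Suppose that $y$, $y'$ have the same letters for $|i|\le s$, with $s$ large. By (T3), their corresponding flights over the
relevant time interval are $O(\gamma^s)$-close in position, direction and timing. Functions in $C^{0,\eta}$ are H\"older along orbits, including across collisions. So after replacing $\gamma$ by $\gamma^\eta$, observables in $C^{0,\eta}$ and
$C^{m,\eta}$ lift to observables of the required kind, with comparable norms.

It remains to exclude~\eqref{eq-approx} for the set $\cA_0$ in Lemma~\ref{lem-D}. Take $y,y'$ from that lemma with $\delta=1/|b|$. Evaluate~\eqref{eq-approx} at the futures of the four points $F^{-n}y$, $F^{-n}y'$, $F^{-n}[y,y']$, $F^{-n}[y',y]$.
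Divide the product of the first two relations by the product of the last two. The values of $u\circ\bar F^n$ cancel exactly, and the values of $u$ cancel up to $O(|b|\gamma^n)$. The temporal distance is unchanged when $\varphi$ is replaced by
$\bar\varphi$, so the alternating sum of $\bar\varphi_n$ is $\cD(y,y')+O(\gamma^n)$. Hence
\[
\textstyle\frac12|b|^{-2}\le|e^{ib\cD(y,y')}-1|\le C(|b|^{-\alpha_1}+|b|\gamma^n).
\]
This is impossible for large $\alpha_1$, $\alpha_2$ and $|b|$. \qed

\subsection{Proof of Theorem~\ref{thm-WIP}}

Since $\beta\ge2$, estimate~\eqref{eq-roof} gives $\varphi\in L^p(Y)$ for some $p>2$. Let $f^Y=\int_0^\varphi f\circ\phi_t\,dt$. This function has mean zero, and $|f^Y|\le C\varphi$. By (T3),
$|f^Y(y)-f^Y(y')|\le C\varphi(y)\gamma^{\eta s}$ if $y$, $y'$ have the same letters for $|i|\le s$, where $\eta$ is the H\"older exponent of $f$. So $f^Y$ is approximated exponentially well in $L^2$ by functions of finitely many letters. The letters
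of a Gibbs-Markov map form an exponentially $\phi$-mixing sequence. Hence $f^Y$ satisfies the weak invariance principle for $F$, by~\cite[Theorem~21.1]{Billingsley}. Since $\varphi\in L^2$, this passes to the flow by the standard change of time
scale~\cite[Section~6]{KM}.

For $f(q,v)=v$, we have $f^Y=q_R-q_0$. This differs from $\bk(a_0)$ by a bounded coboundary. Suppose that the variance vanishes in a direction $\xi$. Then $\la\xi,\bk(a_0)\ra=u\circ\bar F-u$, where $u$ is the sum of the iterates of $\la\xi,\bk\ra$ under the
transfer operator, and is therefore Lipschitz. Evaluating at the fixed points of $\bar F$ gives $\la\xi,\bk(a)\ra=0$ for every letter $a$. By Lemma~\ref{lem-k}, $\xi=0$. \qed

\end{document}
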